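\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint,enumitem}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IT}{\mathbb{T}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\L}{\mathrm{L}}
\renewcommand{\d}{\,\mathrm{d}}
\renewcommand{\i}{\mathrm{i}}
\renewcommand{\Re}{\operatorname{Re}}
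\DeclareMathOperator{\dom}{\mathsf{D}}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\title[The Kato problem without constant rank]{The Kato square root problem for\\ systems of non-constant rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all homogeneous first-order differential operators $D$ with constant coefficients on $\R^n$ such that $D^*AD$ satisfies the Kato square root estimate for every bounded, measurable and accretive matrix $A$. The known sufficient condition, constant rank of the symbol, turns out to be neither necessary nor removable. It has to be replaced by a transversality condition at the frequencies where the rank drops. For instance, the estimate holds for $D(u,v)=(\partial_1u,\partial_2v)$ and fails for $D(u,v)=(\partial_1u,\nabla v)$. Sufficiency rests on a principal part approximation in part of the variables and a square function estimate for several dyadic filtrations. Necessity is proved by lamination.
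\end{abstract}

\maketitle

\section{Introduction and main result}

Let $D=-\i\sum_{j=1}^nD_j\partial_j\neq0$, where the $D_j$ are complex $M\times M'$ matrices, and let $\dom(D)$ be its maximal domain in $\L^2(\R^n;\C^{M'})$. We study the maximal accretive operators
\begin{equation}\label{L}
L\coloneqq D^*AD
\end{equation}
associated with the forms $\langle ADu,Dv\rangle$ on $\dom(D)$. The coefficient $A\colon\R^n\to\C^{M\times M}$ is measurable and \emph{elliptic}: for some $\mu\geq1$ and almost every $x$,
\begin{equation}\label{ellip}
|A(x)|\leq\mu,\qquad \Re\langle A(x)v,v\rangle\geq\mu^{-1}|v|^2\qquad(v\in\C^M).
\end{equation}

Our aim is to decide for which $D$ the Kato square root problem for \eqref{L} has a positive answer. The criterion involves the symbol of $D^*$. We write
\[
T(\xi)\coloneqq\sum_{j=1}^n\xi_jD_j^*,\qquad K(\xi)\coloneqq\ker T(\xi)\qquad(\xi\in\R^n),
\]
and we let $Z$ be the set of all $\zeta\in\R^n$ at which the rank of $T$ is smaller than its maximum.

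\begin{thm}\label{thm:main}
The following are equivalent.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\dom(\sqrt L)=\dom(D)$ for every elliptic $A$.
\item For every elliptic $A$ we have $\dom(\sqrt L)=\dom(D)$ and $\|\sqrt Lu\|_2\sim\|Du\|_2$, with constants that depend only on $D$ and $\mu$.
\item For every $\zeta\in Z$ there is a constant $c$ such that
\begin{equation}\label{cond}
|T(\xi)v|\leq c\,\dist\big(T(\xi)v,\ran T(\zeta)\big)\qquad(\xi\in\R^n,\ v\in K(\zeta)).
\end{equation}
\end{enumerate}
If $D$ is self-adjoint, then they are also equivalent to:
\begin{enumerate}[label=\textup{(\alph*)},start=4]
\item For every elliptic $B$,
\begin{equation}\label{QE}
\int_0^\infty\|tBD(1+t^2BDBD)^{-1}u\|_2^2\,\frac{\d t}{t}\lesssim\|u\|_2^2\qquad(u\in\L^2).
\end{equation}
\end{enumerate}
\end{thm}

Condition \eqref{cond} is empty at $\zeta=0$. Hence it holds if $D$ has \emph{constant rank}, that is, if $Z=\{0\}$. Two other families show what it means in practice.

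\begin{cor}\label{cor:main}
\begin{enumerate}
\item Let $D(u_1,\dots,u_N)=(\nabla_{V_1}u_1,\dots,\nabla_{V_N}u_N)$, where $\nabla_{V_j}$ is the gradient along a non-zero subspace $V_j\subset\R^n$. Then \textup{(a)} holds if and only if all $V_j$ coincide or all $V_j$ are lines.
\item Let $D=-\i(\partial_1+\sum_{j\geq2}A_j\partial_j)$ be symmetric hyperbolic, with Hermitian matrices $A_j$. Then \textup{(a)} holds if and only if the $A_j$ commute.
\end{enumerate}
\end{cor}

The condition in (ii) is the one that Brenner \cite{Brenner} found for well-posedness of such systems in $\L^p$, $p\neq2$.

For $D=\nabla$, statement (b) is Kato's conjecture, proved in \cite{CMcM} for $n=1$ and in \cite{AHLMcT} for all $n$. Axelsson, Keith and McIntosh \cite{AKM} extended it to general first-order systems. We shall use their result in the following form \cite[Thm.~1.1]{AAM}.

\begin{thm}[\cite{AKM,AAM}]\label{thm:AKM}
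If $D$ is self-adjoint and of constant rank, then \eqref{QE} holds for every elliptic $B$, with a constant that depends only on $D$ and $\mu$.
\end{thm}

The rank condition appears in \cite{AAM} as the coercivity hypothesis (H3), namely $\|\nabla u\|_2\lesssim\|Du\|_2$ on the closure of the range of $D$. It is also assumed in the $\L^p$-theory \cite{HMP}. More recent work treats matrix weights \cite{BR}, fractional gradients \cite{Haardt} and kinetic operators \cite{Nystrom}. To our knowledge it has been open whether Theorem~\ref{thm:AKM} and the resulting Kato estimate survive without constant rank, except when the problem decouples or variables can be frozen. Theorem~\ref{thm:main} answers this question for pointwise elliptic coefficients, in all dimensions and for systems of any size. We do not consider coefficients that only satisfy a G\aa rding inequality.

Without constant rank, a function on which $D$ is small need not be locally close to a constant, or to an element of the kernel. For $D(u,v)=(\partial_1u,\partial_2v)$ it is close to a pair $(\phi(x_2),\psi(x_1))$ of arbitrary functions, so the usual principal part acts on a space of infinite dimension. Already the linearization at $A=1$ contains a twisted paraproduct, whose boundedness is a theorem of Kova\v c \cite{Kovac}. Our proof has three components.
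\begin{itemize}
\item The Kato estimate is equivalent to square summability of the increments of Galerkin approximations (Section~\ref{sec:red}). Such bounds go back to the adapted martingales of \cite{CJS} and are known in numerical analysis as quasi-orthogonality \cite{Feischl}.
\item In this form the estimate passes to limits under lamination. Three counterexamples (Section~\ref{sec:ex}) then force \eqref{cond} (Section~\ref{sec:nec}).
\item If \eqref{cond} holds, then the variables can be separated. In one group the symbol has constant rank, and a principal part approximation replaces $A$ by effective coefficients (Section~\ref{sec:ppa}). The other groups are handled by a square function estimate for rational expressions in several dyadic filtrations (Section~\ref{sec:filt}).
\end{itemize}
The pieces are put together in Section~\ref{sec:proof}.

\section{Preliminaries and basic assumptions}

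Norms of functions and operators refer to $\L^2$. We write $\cE_\mu$ for the class of coefficients with \eqref{ellip}, on any product of Euclidean spaces and tori. Implicit constants may depend on $\mu$, the dimensions and the symbols under consideration. By a \emph{symbol} we mean a matrix that depends linearly on $\xi$. The notation $K(\xi)$ and $Z$ is used for whichever symbol is being discussed.

\subsection{Nests}
A \emph{nest} is an increasing sequence $P=(P_k)$ of orthogonal projections on $\L^2(\Omega;\C^M)$, indexed by an interval in $\IZ$. Given $C\in\cE_\mu$, let $G_kf$ be the unique $u\in\ran P_k$ with $P_k(Cu-f)=0$. Thus,
\[
G_k=(P_kCP_k+1-P_k)^{-1}P_k,\qquad\|G_k\|\leq\mu .
\]
Put $\Delta_k\coloneqq G_{k+1}-G_k$ and let $\kappa_\mu(P)$ be the least $\kappa\in[0,\infty]$ such that
\[
\sum_k\|\Delta_kf\|^2\leq\kappa^2\|f\|^2\qquad(f\in\L^2,\ C\in\cE_\mu).
\]
We call $P$ \emph{good} if $\kappa_\mu(P)<\infty$ for all $\mu$. Since $G_lf-P_lu=G_l(f-CP_lu)$ for $l=k,k+1$, we have
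\begin{equation}\label{cea}
\|\Delta_kf\|\lesssim\|(1-P_k)u\|+\|P_{k+1}(f-Cu)\|\qquad(u\in\L^2).
\end{equation}
Two nests indexed by $\IZ$ are \emph{comparable} if
\[
\|(1-P_l)\tilde P_k\|+\|(1-\tilde P_l)P_k\|\lesssim2^{(k-l)/2}\qquad(k\leq l).
\]

\begin{lem}\label{lem:nests}
\begin{enumerate}
\item Every subsequence of $P$ has constant at most $\mu\kappa_\mu(P)^2$.
\item If $P_k^\nu\to P_k$ strongly for each $k$, then $\kappa_\mu(P)\leq\liminf_\nu\kappa_\mu(P^\nu)$.
\item Passing to the components in a subspace of $\C^M$ that reduces all $P_k$ does not increase $\kappa_\mu$.
\item A nest that is comparable to a good nest is good.
\end{enumerate}
\end{lem}

\begin{proof}
From $G_kCG_l=G_{\min(k,l)}$ we get $\Delta_k=\Delta_kC\Delta_k$. The operators $\Delta_k^*$ belong to $C^*$. Hence, for finite sets $F$,
\[
\Big|\Big\langle\sum_{k\in F}\Delta_kf,g\Big\rangle\Big|\leq\mu\kappa_\mu(P)\Big(\sum_{k\in F}\|\Delta_kf\|^2\Big)^{1/2}\|g\|,
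\]
which gives (i). In (ii) the Galerkin operators converge strongly, and for (iii) we take $C$ block diagonal. For (iv), let $\tilde P$ be good and apply \eqref{cea} with $u=\tilde G_kf$. Telescope towards $-\infty$ in the first term and towards $+\infty$ in the second. As $\tilde P_lC\tilde\Delta_l=0$, we obtain $\|\Delta_kf\|\lesssim\sum_l2^{-|k-l|/2}\|\tilde\Delta_lf\|$. Young's inequality concludes.
\end{proof}

On $\R^d$, let $E_k$ be the averaging operator over dyadic cubes of sidelength $2^{-k}$ and $S_k$ the Fourier multiplier $1_{|\xi|\leq2^k}$. For $k\leq l$ we have
\begin{equation}\label{SE}
\|(1-E_l)S_k\|\lesssim2^{k-l},\qquad\|(1-S_l)E_k\|\lesssim2^{(k-l)/2}.
\end{equation}
The first bound is Poincar\'e's inequality. The second follows from
\begin{equation}\label{transl}
\|g(\cdot+h)-g\|^2\lesssim2^k|h|\,\|g\|^2\qquad(g\in\ran E_k).
\end{equation}

\subsection{Transference}
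We identify translation invariant nests with their Fourier multipliers. For a matrix $S$, let $\Pi(S)$ be the spectral projection of $S^*S$ for $[0,1]$. The \emph{spectral nest} of a symbol $T$ is $\Pi(2^{-k}T(\xi))$, $k\in\IZ$. We call $T$ good if this nest is good, and we write $\kappa_\mu(T)$ for its constant.

The next lemma is in the spirit of de Leeuw \cite{deLeeuw}. The lacunary frequencies to which we shall apply it are those of Bourgain's transference argument \cite{Bourgain}.

\begin{lem}\label{lem:transf}
Let $p_k(\xi)$ be a nest on $\R^n$.
\begin{enumerate}
\item If $\Phi\colon\R^d\to\R^n$ is linear and each $p_k$ is continuous at $\Phi\eta$ for almost every $\eta$, then $\kappa_\mu(p\circ\Phi)\leq\kappa_\mu(p)$.
\item Let $\omega_1^\nu,\dots,\omega_r^\nu\in\R^n$ and let $\lambda_0^\nu<\dots<\lambda_m^\nu$ be powers of $2$ that tend to $\infty$ with $\nu$. Suppose that, for all $k$ and all $\eta\in\IZ^r$, each singular value of $S_\nu\coloneqq T(\sum_i\eta_i\omega_i^\nu)/\lambda_k^\nu$ tends to $0$ or $\infty$, and that $\Pi(S_\nu)\to q_k(\eta)$. Then the nest $q$ on $\IT^r$ satisfies $\kappa_\mu(q)\leq\mu\kappa_\mu(T)^2$.
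\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathbb G$ be $\R^d$ or $\IT^d$, let $\Phi$ be affine and $\eps>0$. On $\mathbb G\times\R^n$, with dual variables $(\eta,\xi)$, the nest $p_k(\xi)$ has constant $\kappa_\mu(p)$ by Fubini's theorem. A shear, a dilation and a modulation transform it into $p_k(\Phi\eta+\eps\xi)$, and they preserve $\cE_\mu$. So, if such multipliers converge almost everywhere to $q_k(\eta)$, then $\kappa_\mu(q)\leq\kappa_\mu(p)$ by Lemma~\ref{lem:nests}\,(ii). For (i), let $\eps\to0$. For (ii), take $\eps=1$ and use Lemma~\ref{lem:nests}\,(i). The perturbation $T(\xi)/\lambda_k^\nu\to0$ does not affect the limit.
\end{proof}

Let $\rho_\zeta$ be the orthogonal projection onto $(\ran T(\zeta))^\perp$. The \emph{localization} of $T$ at $\zeta$ is the symbol $T_\zeta(\xi)\coloneqq\rho_\zeta T(\xi)|_{K(\zeta)}$. Condition \eqref{cond} says that $|T(\xi)v|\lesssim|T_\zeta(\xi)v|$ on $K(\zeta)$.

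\begin{lem}\label{lem:stable}
If $T$ is good, then so are its direct summands, $T\circ\Phi$ for linear $\Phi$, $UTV$ for invertible matrices $U,V$, and all localizations $T_\zeta$.
\end{lem}

\begin{proof}
By homogeneity, $2^k$ is a singular value of a given symbol only on a null set. So the first two claims follow from Lemmas~\ref{lem:nests}\,(iii) and \ref{lem:transf}\,(i). If $P$ is the spectral nest of $T$, then the nest with ranges $V^{-1}\ran P_k$ is good, as one sees by replacing $C$ with $(V^{-1})^*CV^{-1}$. It is comparable to the spectral nest of $UTV$.

Finally, block elimination with respect to $K(\zeta)\oplus K(\zeta)^\perp$ gives
\[
T(\eta+\nu\zeta+\xi/\nu)=(1+o(1))\big((T_\zeta(\eta)+o(1))\oplus\nu T'\big)(1+o(1))\qquad(\nu\to\infty),
\]
with $T'$ invertible. The spectral projections therefore converge almost everywhere to $\Pi(2^{-k}T_\zeta(\eta))\oplus0$, and the proof of Lemma~\ref{lem:transf} applies.
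\end{proof}

\section{Reduction to a discrete square function estimate}\label{sec:red}

\begin{prop}\label{prop:red}
Each of \textup{(a)} and \textup{(b)} in Theorem~\ref{thm:main} holds if and only if $T$ is good. If $D$ is self-adjoint, then the same is true for \textup{(d)}.
\end{prop}

\begin{proof}
We identify $T$ with $D^*$ and let $P$ be its spectral nest. Put $C=A^{-1}$, which is elliptic, and
\[
R_t\coloneqq(C+t^2T^*T)^{-1},\qquad\Theta_t\coloneqq tTR_t .
\]
Testing the equation that defines $R_t$ gives
\begin{equation}\label{two}
\|\Theta_tCv\|\lesssim t\|Tv\|,\qquad\|\Theta_tT^*h\|\lesssim t^{-1}\|h\|.
\end{equation}
Apply this to $f=CG_{-m}f+\sum_{-m\leq k<m}C\Delta_kf+(f-CG_mf)$ and let $m\to\infty$. We get $\|\Theta_tf\|\lesssim\sum_k\min\{2^kt,(2^kt)^{-1}\}\|\Delta_kf\|$. Conversely, \eqref{cea} with $u=R_tf$ yields $\|\Delta_kf\|\lesssim\|\Theta_tf\|$ for $t\sim2^{-k}$. Thus,
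\begin{equation}\label{equiv}
\int_0^\infty\|\Theta_tf\|^2\,\frac{\d t}t\sim\sum_k\|\Delta_kf\|^2 .
\end{equation}
For $u\in\dom(D)$ one checks that $AD(1+t^2L)^{-1}u=R_tDu$, and hence $tL(1+t^2L)^{-1}u=\Theta_tDu$. The quadratic estimates for maximal accretive operators \cite[Ch.~7]{Haase} now give
\begin{equation}\label{root}
\|\sqrt Lu\|^2\sim\sum_k\|\Delta_kDu\|^2\qquad(u\in\dom(D)\cap\dom(\sqrt L)).
\end{equation}

Suppose that $T$ is good. Since $\dom(L)$ is a core for $D$, we find $\|\sqrt Lu\|\lesssim\|Du\|$ on $\dom(D)$, and likewise for $L^*$. The reverse bound follows from $\|Du\|^2\lesssim\|\sqrt Lu\|\|\sqrt{L^*}u\|$ on $\dom(L)$, which is a core for $\sqrt L$. This proves (b), and (b) implies (a).

Suppose that $\kappa_\mu(T)=\infty$. For each $j$, pick $C_j\in\cE_\mu$, a unit vector $f_j$ and a finite set of indices over which $\sum\|\Delta_kf_j\|^2>j$. After a dilation, these indices are non-negative. Changing $C_j$ within $\cE_\mu$ outside a ball $B_j$ changes $G_kf_j$ by at most $2\mu^2\|1_{B_j^c}G_kf_j\|$, so the inequality persists if $B_j$ is large. Translating the balls apart, we obtain one $C\in\cE_\mu$ for which $\sum_{k\geq0}\|\Delta_kf\|^2$ is unbounded on the unit sphere. This sum does not change if $f$ is replaced by $f-CG_0f\in\ran(1-P_0)$, and the latter function is $Du$ for some $u$ with $\|u\|\leq\|Du\|$. If (a) held for $A=C^{-1}$, then the closed graph theorem and \eqref{root} would bound the sum by a multiple of $\|f\|^2$. So (a) fails.

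If $D$ is self-adjoint, put $C=B^{-1}$ and redefine $\Theta_t\coloneqq tBD(1+t^2BDBD)^{-1}B$. As $BD$ is bisectorial, \eqref{two} still holds. For $u=(1+t^2BDBD)^{-1}Bf$ we have $tDu=C\Theta_tf$ and $f-Cu=tD\Theta_tf$. So \eqref{equiv} holds as well, and the claim about (d) follows.
\end{proof}

\section{Three obstructions}\label{sec:ex}

For $\xi\in\R^2$ we consider the Kronecker blocks
\[
J_\ell(\xi)\coloneqq\xi_1+\xi_2\mathcal N\ \text{ on }\C^\ell,\qquad\Lambda_\ell(\xi)(v_0,\dots,v_\ell)\coloneqq(\xi_1v_{j-1}+\xi_2v_j)_{j=1}^\ell,
\]
where $\mathcal N$ is a nilpotent Jordan block. If $\ell\geq1$, then the kernel of $\Lambda_\ell(e_2)$ is the $v_0$-axis and that of $\Lambda_\ell(e_1)$ is the $v_\ell$-axis.

On a torus with coordinates $\theta_1,\dots,\theta_r$, let $\bd_0$ be the mean and $\bd_1,\dots,\bd_r$ the martingale differences. So $\bd_i$ retains the frequencies $\eta$ whose last non-zero entry is $\eta_i$. Random variables with finitely many values are realized as functions of the coordinates. In Lemma~\ref{lem:transf}\,(ii), $\nu$ runs through the powers of $2$.

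\subsection{Jordan blocks}
Here we use the classical tree ordering of the Haar system, which also underlies Karagulyan's lower bound for directional Hilbert transforms \cite{Karagulyan}.

\begin{lem}\label{lem:jordan}
If $\ell\geq2$, then $J_\ell$ is not good.
\end{lem}

\begin{proof}
If $|\xi_1|\ll|\xi_2|$, then $\ell-1$ singular values of $J_\ell(\xi)$ are of size $|\xi_2|$. The remaining one is of size $|\xi_1|^\ell|\xi_2|^{1-\ell}$, with singular vector close to $\ker\mathcal N$. Let $\sigma$ be a permutation of $\{1,\dots,r\}$, let $N=2r+2$, and choose
\[
\omega_i^\nu=\big(\nu^{(\ell-1)Ni+2\sigma(i)},\nu^{\ell Ni}\big),\qquad\lambda_k^\nu=\nu^{\ell(2k+1)}\quad(0\leq k\leq r).
\]
If the last non-zero entry of $\eta$ is $\eta_i$, then the small singular value at $\sum_j\eta_j\omega_j^\nu$ is of size $\nu^{2\ell\sigma(i)}$ and the others are $\gtrsim\nu^{\ell N}$. The component of the limiting nest in $\ker\mathcal N$ is therefore
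\[
P_k=\bd_0+\sum_{\sigma(i)\leq k}\bd_i .
\]
Suppose that $J_\ell$ is good. Then $\kappa_2(P)$ is bounded independently of $r$ and $\sigma$. For $|b|\leq1$ and $C=1+zb$, $|z|\leq1/2$, we have $G_k=P_k-zP_kbP_k+O(z^2)$. Cauchy's estimate gives
\begin{equation}\label{lin}
\sum_k\|(P_{k+1}bP_{k+1}-P_kbP_k)f\|^2\lesssim\|f\|^2 .
\end{equation}

Index the coordinates by the vertices $v$ of a binary tree of depth $h$, parents before children, and let $\eps_v$ be a fair sign that depends on $\theta_v$. A path starts at the root and turns right at $v$ if $\eps_v=1$, and left otherwise. Let $\chi_v$ indicate that it visits $v$, and set
\[
f=\sum_{v\text{ inner}}\chi_v\eps_v,\qquad b=\sum_{v\text{ leaf}}\chi_v\eps_v .
\]
Then $\|f\|^2=h$ and $|b|=1$. Let $\sigma$ list every vertex after its left subtree and before its right subtree. If $v$ is a leaf and $\sigma(v)=k+1$, then $P_{k+1}f=P_kf$, and on $\{\chi_v=1\}$ this function equals the number of right turns. Applying $\bd_v$ to the $k$-th term in \eqref{lin} gives $\chi_v\eps_vP_kf$. So the left-hand side is at least the second moment of the number of right turns. This is at least $h^2/4$, a contradiction for large $h$.
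\end{proof}

\subsection{A random network}
The other two obstructions come from one finite-dimensional example. Take a binary tree of depth $h$ with root $o$, and number its leaves from left to right. An edge $e$ leads to the leaves in an interval $[k_e,k_e']$. Let $\sigma_e,\sigma_e'$ be fair signs and let $\tau_e\in\{0,1\}$ have mean $1/10$, all independent. With $m=2^h+1$, we realize them on a torus with coordinates $\vartheta_1,\dots,\vartheta_m$ as functions of $\vartheta_{k_e}$, $\vartheta_m$ and $\vartheta_{k_e'+1}$, respectively. Put
\[
X_e\coloneqq\tau_e\sigma_e+(1-\tau_e)\sigma_e'\in\{\pm1\},
\]
and let $\bE_k$, $0\leq k<m$, be the conditional expectation given $\vartheta_1,\dots,\vartheta_k$. Then $\bE_kX_e$ equals $0$ for $k<k_e$, it equals $\sigma_e/10$ for $k_e\leq k\leq k_e'$, and it equals $\tau_e\sigma_e$ afterwards. Let $\mathsf A_k$ be the adjacency matrix with these weights, let $\mathsf L\geq0$ be the unweighted graph Laplacian, and put $\delta=1/500$.

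\begin{lem}\label{lem:network}
Let $s\in\{0,1\}$, $\sM_k\coloneqq\delta(1+s\mathsf L)+\i\mathsf A_k$ and $U^k\coloneqq\sM_k^{-1}1_{\{o\}}$. Then
\[
\sum_{k=1}^{2^h}\IE|U^k-U^{k-1}|^2\gtrsim1.4^h .
\]
\end{lem}

\begin{proof}
Fix $k$ and let $o=v_0,\dots,v_h$ be the path to the $k$-th leaf. With probability at least $0.9^h$, all $h$ edges that branch off this path have $\bE_kX_e=0$. We work on this event and put $y_j=|U^k(v_j)|$, $y_{h+1}=0$.

Let $v'$ be the child of $v_j$ that is off the path. On the subtree of $v'$, the vector $U^k$ solves a system with real part at least $\delta$ and right-hand side $s\delta U^k(v_j)1_{\{v'\}}$. Thus $|U^k(v')|\leq y_j$. The diagonal entries of $\sM_k$ lie in $[\delta,4\delta]$, and the entries along the path have a common modulus in $[1/10,1/5]$. The equation at $v_j$, $j\geq1$, therefore gives $y_{j-1}\leq y_{j+1}+y_j/10$, so that $y_{h-j}\leq1.1^jy_h$. The equations at the root and at the leaf give $1\leq y_0+y_1$ and $y_{h-1}\geq\delta y_h$. Hence $y_{h-1}\gtrsim1.1^{-h}$.

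The entry of $\sM_{k-1}(U^k-U^{k-1})=(\sM_{k-1}-\sM_k)U^k$ at $v_h$ has modulus $y_{h-1}/10$. It follows that $|U^k-U^{k-1}|\gtrsim1.1^{-h}$. It remains to note that $2\cdot0.9/1.1^2>1.4$.
\end{proof}

\subsection{Laminates}
We now use a torus with the \emph{slow} coordinates $\vartheta_k$ from above and with \emph{fast} coordinates $\theta_i$, each declared \emph{horizontal} or \emph{vertical}. The operators $\bd_i$ act on the fast coordinates only. Let $\mathbf H$ and $\mathbf V$ be the sums of the horizontal and of the vertical $\bd_i$. In Lemma~\ref{lem:transf}\,(ii) we assign to $\theta_i$ the frequency $\nu^{2m+2i}e_1$ if it is horizontal and $\nu^{2m+2i}e_2$ if it is vertical. To $\vartheta_k$ we assign $\nu^{2k}\xi_*$, with $\xi_*$ to be chosen, and we take $\lambda_k^\nu=\nu^{2k+1}$ for $0\leq k<m$.

\begin{lem}\label{lem:hodge}
If $\ell\geq1$, then $J_1\oplus\Lambda_\ell$ is not good.
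\end{lem}

\begin{proof}
Take $\xi_*=e_1$. The limiting nest is diagonal. We keep its first component and its $v_0$-component, which are
\[
\bE_k\bE_{\mathrm{hor}}\quad\text{and}\quad\mathbf V+\bE_k\bd_0 .
\]
Here $\bE_{\mathrm{hor}}$ averages over all horizontal coordinates. It suffices to show that the constant of this nest is unbounded in $h$ for one fixed $\mu$.

We use $h+1$ vertical coordinates, carrying variables $Y_0,\dots,Y_h$ that are uniform on \{left, right, stop\}. They steer a walk from the root, with $Y_j$ used at depth $j$. For a vertex $v$ of depth $j$, let $\Omega_v$ be the event that the walk reaches $v$, and put
\[
\chi_v\coloneqq3^{(j+1)/2}\,1_{\Omega_v\cap\{Y_j=\text{stop}\}} .
\]
These functions are orthonormal and have disjoint supports. For every edge $e$ from such a vertex $v$ to a child $v'$, we insert a horizontal coordinate $\theta_e$ after $Y_0,\dots,Y_{j-1}$ and before $Y_j$. We write $j(e)=j$ and set
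\[
\psi_e\coloneqq\chi_v+X_e\chi_{v'},\qquad b\coloneqq\sum_e3^{-j(e)/2}e^{\i\theta_e}\psi_e .
\]
Then $|b|\leq2\sqrt3+3$. Let $z=\i+\delta/6$, let $c=-z(\deg v+\i\delta)$ on the support of $\chi_v$, and let $c=1$ elsewhere. Since $\Re c\geq\delta/2$, the form
\[
c\,\phi\overline{\phi'}+z(w-b\phi)\overline{(w'-b\phi')}
\]
in $(\phi,w),(\phi',w')\in\C^2$ defines a coefficient $C\in\cE_\mu$, with $\mu$ independent of $h$.

We look for $G_k(\chi_o,0)=(\phi,w)$ with $\phi=\sum_v\phi_v(\vartheta_1,\dots,\vartheta_k)\chi_v$. As $\bd_0(b\phi)=0$, the second Galerkin equation is solved by $w=\mathbf V(b\phi)$. The first one then reads
\[
\bE_k\bE_{\mathrm{hor}}\big(c\phi+z\bar b\,\mathbf H(b\phi)\big)=\chi_o .
\]
For an edge $e$ as above, $\bd_e(b\phi)=3^{j/2}e^{\i\theta_e}1_{\Omega_v}\langle\phi,\psi_e\rangle$, where the inner product is taken in the vertical coordinates. Therefore
\[
\bE_{\mathrm{hor}}\big(\bar b\,\mathbf H(b\phi)\big)=\sum_e\langle\phi,\psi_e\rangle\psi_e .
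\]
Because $X_e^2=1$, the equation becomes $z(\mathsf A_k-\i\delta)(\phi_v)_v=1_{\{o\}}$. Its solution is $(\phi_v)_v=\i z^{-1}U^k$ with $s=0$, and Lemma~\ref{lem:network} completes the proof.
\end{proof}

The last example is a series--parallel laminate. See \cite{Milton} for the relation between laminates and electrical networks.

\begin{lem}\label{lem:toeplitz}
Let $T$ be a symbol on $\R^3$ with $T(e_3)$ injective. Suppose that, on the plane $\xi_3=0$, it has constant rank and a direct summand $\Lambda_\ell$ with $\ell\geq1$. If $T_\zeta(e_3)$ is injective for every $\zeta\neq0$ in this plane, then $T$ is not good.
\end{lem}

\begin{proof}
By compactness, for $\zeta$ in the plane and $|t|\ll|\zeta|$,
\[
|T(\zeta+te_3)(v+w)|\sim|t||v|+|\zeta||w|\qquad(v\in K(\zeta),\ w\perp K(\zeta)).
\]
With $\xi_*=e_3$, the $v_0$-component of the limiting nest is therefore $\bE_k(\bd_0+\mathbf V)$.

We use $2h$ fast coordinates, alternately horizontal and vertical, to steer a walk from the root. At an inner vertex, the next horizontal coordinate decides whether it stops, enters the left edge or enters the right edge, with probability $1/3$ each. On an edge, the next vertical coordinate makes it stop with probability $2/3$ and proceed to the child otherwise. It always stops at a leaf. Put
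\[
g_e\coloneqq\delta-\i X_e,\qquad g_v\coloneqq\delta+\i\sum_{e\ni v}X_e .
\]
Let $C$ be $3g_v$, $2g_e$ or $g_v$ according as the walk stops at an inner vertex $v$, on an edge $e$ or at a leaf $v$. Then $C\in\cE_{500}$.

Let $u=G_k1$ and $c=\bE_kC$. The Galerkin equations say that $\mathbf Hu=0$, $\mathbf V(cu)=0$ and $\bd_0(cu)=1$. So the conditional mean of $u$ is preserved in horizontal steps, and that of $cu$ is preserved in vertical steps. For $v$ of depth $j$, let $3^jU(v)$ and $3^jI(v)$ be the means of $u$ and $cu$, in the fast coordinates, over the event that the walk reaches $v$. Then $I(o)=1$, and the horizontal and vertical steps give
\[
I(v)=(\bE_kg_v)U(v)+\sum_{v'\text{ child of }v}I(v'),\qquad I(v')=(\bE_kg_{vv'})\big(U(v)-U(v')\big).
\]
This is the system $\sM_kU=1_{\{o\}}$ with $s=1$. The walk stops at $v$ with probability at least $9^{-j}/3$, and the mean of $u$ over this event is $3^jU(v)$. Hence $\|\Delta_{k-1}1\|^2\geq\frac13\IE|U^k-U^{k-1}|^2$, and we conclude by Lemma~\ref{lem:network}.
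\end{proof}

\section{Necessity of the symbol condition}\label{sec:nec}

We first record a consequence of \eqref{cond}. If it holds at $\zeta$, then for $\xi$ close to $\zeta$,
\begin{equation}\label{dec}
|T(\xi)v|+|w|\lesssim|T(\xi)(v+w)|\qquad(v\in K(\zeta),\ w\perp K(\zeta)).
\end{equation}
Indeed, the left-hand side is controlled by $|T(\xi)v+T(\zeta)w|$, and the error $|\xi-\zeta||w|$ can be absorbed. In particular, $K(\xi)\subset K(\zeta)$ for such $\xi$.

\begin{lem}\label{lem:qual}
If $T$ is good and $\zeta\in Z$, then $\ker T_\zeta(\xi)=K(\zeta)\cap K(\xi)$ for all $\xi$.
\end{lem}

\begin{proof}
We use Lemma~\ref{lem:stable} throughout. First let $n=2$ and $\zeta=e_2$. By Kronecker's theorem \cite[Ch.~XII]{Gantmacher}, some $UTV$ is a direct sum of blocks $J_\ell$ with $\ell\geq1$, blocks $\Lambda_\ell$ with $\ell\geq0$, and blocks that are injective at $e_2$. Here $\Lambda_0$ is the zero map on $\C$. As the rank drops at $e_2$, some $J_\ell$ occurs. Lemmas~\ref{lem:jordan} and \ref{lem:hodge} leave only
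\[
UT(\xi)V=0\oplus\xi_1\mathrm{Id}\oplus T'(\xi),\qquad T'(e_2)\text{ injective}.
\]
The claim follows. We also see that at points of maximal rank, $K(\xi)$ is the common kernel of all values of $T$.

In general, we may assume that $\zeta$ and $\xi$ span a plane $F$. The claim is clear if $K(\zeta)$ is the common kernel of $T$ on $F$. By the first step, it therefore holds whenever $T|_F$ does not have constant rank. It also holds if $T|_F$ has constant rank and its normal form has no block $\Lambda_\ell$ with $\ell\geq1$.

In the remaining case $F\subset Z$. Pick $\xi_*\notin Z$. For $0\neq\eta\in F$, the first step applies in the plane spanned by $\eta$ and $\xi_*$. It yields $K(\xi_*)\subset K(\eta)$ and $\ker T_\eta(\xi_*)=K(\xi_*)$. Restrict $T$ to $F+\R\xi_*$, split off the zero summand $K(\xi_*)$, and put the restriction to $F$ in normal form. The resulting symbol is good, which contradicts Lemma~\ref{lem:toeplitz}.
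\end{proof}

\begin{prop}\label{prop:nec}
A good symbol satisfies \eqref{cond} for every $\zeta\in Z$.
\end{prop}

\begin{proof}
We prove the following by induction on $M$: if $T$ is good and $S$ is a symbol with $K(\xi)\subset\ker S(\xi)$ for all $\xi$, then $|S(\xi)v|\lesssim|T(\xi)v|$. By Lemmas~\ref{lem:stable} and \ref{lem:qual}, this statement applies to the pair $T_\zeta$, $T|_{K(\zeta)}$ and gives \eqref{cond}.

Both $S$ and $T$ vanish on the subspace $\{T=0\}$. By homogeneity and compactness, it suffices to consider $\xi$ near a point $\zeta$ with $T(\zeta)\neq0$. If $\zeta\notin Z$, then the non-zero singular values of $T(\xi)$ are locally bounded below, and we are done. If $\zeta\in Z$, then $\dim K(\zeta)<M$, and the induction hypothesis for $T_\zeta$ gives
\[
|T(\xi)v|+|S(\xi)v|\lesssim|T_\zeta(\xi)v|\qquad(v\in K(\zeta)).
\]
Thus \eqref{dec} holds. With $v,w$ as there, $|S(\xi)(v+w)|\lesssim|T(\xi)v|+|w|\lesssim|T(\xi)(v+w)|$.
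\end{proof}

\section{A square function estimate for several filtrations}\label{sec:filt}

We work on $\R^{d_1}\times\dots\times\R^{d_N}$, with points $x=(x_1,\dots,x_N)$. A \emph{schedule} is a finite sequence of partitions $\cD_k$ into boxes $Q=Q_1\times\dots\times Q_N$. Each $\cD_k$ is a product of generations of dyadic cubes, and $\cD_{k+1}$ arises from it by passing to the next generation in one direction $j(k)$. In this section, $E^j=(E_k^j)_k$ averages in $x_j$ over $Q_j$, and $\sd_k^j\coloneqq E_{k+1}^j-E_k^j$.

For $S\subset\{1,\dots,N\}$, let $\cA_S$ consist of the sequences of operators
\[
X=\beta Y^{-1}\beta',\qquad Y=b_0+\sum_{j\in S}b_jE^jb_j',
\]
where $\beta,\beta',b_j,b_j'$ are bounded matrix-valued functions and all $Y_k$ are invertible. Constants may depend on the sizes and bounds of these matrices and on $\sup_k\|Y_k^{-1}\|$, but never on the schedule. We write $\cA$ when $S$ contains all directions.

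The class $\cA_S$ contains the multiplication operators and $E^j=2-2(1+E^j)^{-1}$ for $j\in S$. It is closed under sums, adjoints, complex conjugation and the formation of block matrices. It is also closed under products and uniformly bounded inverses, by the usual linearizations
\[
\begin{pmatrix}Y_1&-\beta_1'\beta_2\\0&Y_2\end{pmatrix},\qquad\begin{pmatrix}Y&-\beta'\\\beta&0\end{pmatrix}.
\]
An element of $\cA_S$ acts fiberwise in the variables outside $S$, and it does not change at steps with $j(k)\notin S$.

\begin{thm}\label{thm:filt}
If $X\in\cA$, then
\[
\sum_k\|(X_{k+1}-X_k)f\|^2+\big\|\sup_k|X_kf|\big\|^2\lesssim\|f\|^2 .
\]
\end{thm}

\subsection{Kernels}
Let $\cB_S$ be the algebra of sequences $X=\sum_{U\subset S}X_U$, where on $Q\in\cD_k$,
\[
X_{U,k}f(x)=\fint_{Q_U}\sk_U(x,y_U)f(y_U,x_{U^c})\d y_U,\qquad Q_U=\prod_{j\in U}Q_j,
\]
with uniformly bounded kernels $\sk_U=\sk_{U,k}$. Conjugating by $e^{\i\lambda\cdot x_i}$ and letting $|\lambda|\to\infty$ deletes, in the strong limit, exactly the terms with $i\in U$. So the decomposition is unique.

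\begin{lem}\label{lem:structure}
Let $X\in\cA_S$.
\begin{enumerate}
\item $X\in\cB_S$, and $X_U\in\cA_U$ for all $U\subset S$.
\item For each $i\in S$ there are $X^0,X^1,X^2,W\in\cA_{S\setminus\{i\}}$ such that
\begin{equation}\label{wood}
X=X^0+X^1HE^iX^2,\qquad X^0=\sum_{U\not\ni i}X_U .
\end{equation}
Here $H$ is the inverse of $E^iWE^i$ on $\ran E^i$, and $HE^i\in\cA_S$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Y_{(i)}=Y-b_iE^ib_i'$. The operators $Y_{(i)}$ and $Y_{(i)}^*$ are strong limits of unitary conjugates of $Y$ and $Y^*$. So $Y_{(i)}$ is invertible, with the same bound as $Y$. Woodbury's formula gives the first identity in \eqref{wood} with
\[
X^0=\beta Y_{(i)}^{-1}\beta',\quad X^1=-\beta Y_{(i)}^{-1}b_i,\quad X^2=b_i'Y_{(i)}^{-1}\beta',\quad W=1+b_i'Y_{(i)}^{-1}b_i,
\]
and $HE^i=E^i-E^ib_i'Y^{-1}b_iE^i$.

We show $Y^{-1}\in\cB_S$ by induction on $|S|$, the case $S=\emptyset$ being clear. The operator $1-Y_{(i)}^{-1}Y=-Y_{(i)}^{-1}b_iE^ib_i'$ lies in $\cB_S$, and all its terms have $i\in U$. The product $O$ of these operators over $i\in S$ has only the term $U=S$, and $O=1-X'Y$ with $X'\in\cB_S$. In the same way we find $O'=1-YX''$. Then
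\[
Y^{-1}=X'+OX''+OY^{-1}O' .
\]
For frozen $x_{S^c}$, the last operator maps $\L^1(Q_S)$ to $\L^\infty(Q_S)$ for the normalized measure, so it has a bounded kernel. Uniqueness now gives the formula for $X^0$. Iterating it, we get $\sum_{U'\subset U}X_{U'}\in\cA_U$, and $X_U\in\cA_U$ follows by inclusion--exclusion.
\end{proof}

Doob's inequality and (i) give the maximal estimate in Theorem~\ref{thm:filt}.

\subsection{A Carleson estimate}
We adapt the convexity method for entangled dyadic forms of Kova\v c \cite{KovacB,Kovac} and Stip\v ci\'c \cite{Stipcic}. There the factors are fixed functions. Here they also include kernels of inverses, which change with the box.

Given $Q\in\cD_k$, let $\IE_Q$ be the expectation over independent uniform points $x_j^a\in Q_j$, $a=1,2,\dots$, called \emph{copies}. For a multi-index $e$, put $x^e=(x_1^{e_1},\dots,x_N^{e_N})$. Fix a bounded function $F\geq1$. An \emph{$S$-factor} is either a value $F(x^e)$ or a kernel value $\sk_U(x^e,x_U^{e'})$ of a scalar element of $\cA_S$, where $e_i\neq e_i'$ for $i\in U$. An \emph{$S$-monomial} is a finite product of $S$-factors, and a \emph{weight} is a finite product of values of $F$. If $g$ involves only one copy of $x_j$, then $\langle g\rangle_I$ denotes its mean over $I$ in that copy, and
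\[
\osc_jg\coloneqq\max_{I\text{ child of }Q_j}|\langle g\rangle_I-\langle g\rangle_{Q_j}| .
\]

\begin{lem}\label{lem:carleson}
Let $j\notin S$, let $g$ be an $S$-monomial that involves only one copy of $x_j$, and let $h$ be a weight. There is $r\geq1$, depending only on the number and arrangement of the factors and the sizes of the matrices involved, such that for all $R\in\cD_{k_0}$,
\[
\sum_{\substack{k\geq k_0\\ j(k)=j}}\ \sum_{\substack{Q\in\cD_k\\ Q\subset R}}|Q|\,\IE_Q\big[h\,(\osc_jg)^2\big]\lesssim\int_RF^r .
\]
The constant does not depend on $F$.
\end{lem}

\begin{proof}
We use induction on $|S|$. The \emph{drift} of a monomial $\Psi$ at $Q\in\cD_k$ is the mean of $\IE_{Q'}\Psi$ over the boxes $Q'\in\cD_{k+1}$ in $Q$, minus $\IE_Q\Psi$.

\smallskip\noindent\textbf{Step 1: Directions in $S$.}
Let $\Psi$ be an $S$-monomial and $j(k)=i\in S$. Kernel factors with $i\notin U$ are $(S\setminus\{i\})$-factors by Lemma~\ref{lem:structure}\,(i). In the other ones we insert \eqref{wood} and write out the kernel of the composition, with new copies for the intermediate variables. This expresses $\IE_Q\Psi$ as a finite sum of terms
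\begin{equation}\label{expand}
\IE\Big[\prod_a\langle g_a\rangle_{Q_i}\prod_c\mathsf h_c(Q_i)\Big].
\end{equation}
Here $g_a$ is the $(S\setminus\{i\})$-monomial that collects the factors containing $x_i^a$, and $\mathsf h_c(Q_i)$ is a kernel entry of $H$, which does not involve $x_i$. The expectation is over the copies of the other variables. For $\IE_{Q'}\Psi$ we get the same expression with a child $I$ in place of $Q_i$.

Let $V_I=\langle W\rangle_I-\langle W\rangle_{Q_i}$. Its mean over $I$ vanishes, and the inverse $H_I$ of $\langle W\rangle_I$ satisfies
\[
H_I-H=-HV_IH_I=-HV_IH+HV_IHV_IH_I .
\]
All operators on the right have bounded kernels. Hence $\mathsf h_c(I)-\mathsf h_c(Q_i)=O(\gamma)$, and the mean of this difference over $I$ is $O(\gamma^2)$. Here $\gamma^2$ is a finite sum of averages, over further copies, of $(\osc_ig')^2$, with $g'$ a kernel entry of $W$. The increment of $\langle g_a\rangle$ has mean zero and is bounded by $\osc_ig_a$.

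Now multiply out in \eqref{expand}. The terms of first order cancel, and superfluous factors are bounded by averages of weights. So the modulus of the drift of $\Psi$ is at most a constant times a finite sum of terms $\IE_Q[h'(\osc_ig')^2]$, with weights $h'$ and $(S\setminus\{i\})$-monomials $g'$. By the induction hypothesis, these drifts, multiplied by $|Q|$, are absolutely summable over $Q\subset R$, with bound $\int_RF^r$ for some $r$.

\smallskip\noindent\textbf{Step 2: Directions outside $S$.}
The constant $1$ is a kernel for every $U$. Taking real and imaginary parts and adding constants, we may thus assume that all factors of $g$ are at least $1$. Choose $m$ so large that only copies $1,\dots,m$ occur, and relabel so that $g$ uses $x_j^1$ and $h$ uses only $x_j^3,\dots,x_j^m$. Grouping the factors, we write
\[
gh=\prod_{e\in\{1,\dots,m\}^{S^c}}\varphi_e(x_{S^c}^e),
\]
where $\varphi_e\geq1$ also depends on copies of the variables in $S$. Define
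\[
\Psi\coloneqq\sum_\lambda\prod_{e\in\{1,\dots,m\}^{S^c}}\varphi_{\lambda(e)}(x_{S^c}^e).
\]
The sum runs over all families $\lambda=(\lambda_l)_{l\in S^c}$ of self-maps of $\{1,\dots,m\}$, and $\lambda(e)=(\lambda_l(e_l))_l$.

Let $j(k)=l\notin S$, so that no kernel changes. Summing over $\lambda_l$ and averaging over the copies of $x_l$ first, we see that $\IE_Q\Psi$ is a sum of terms $\IE\langle\psi\rangle_{Q_l}^m$ with $\psi\geq1$. Since
\[
t^m-s^m-ms^{m-1}(t-s)\geq s^{m-2}(t-s)^2\qquad(s,t>0),
\]
the drift of $\Psi$ is non-negative and dominates each $\IE[\langle\psi\rangle_{Q_l}^{m-2}(\osc_l\psi)^2]$ up to a constant. Take $l=j$ and let all other maps in $\lambda$ be the identity. Writing $h=\prod_{a=3}^mh_a(x_j^a)$, we have
\[
\psi=g+1+\sum_{a=3}^mh_a,\qquad\langle\psi\rangle_{Q_j}^{m-2}\geq\prod_{a=3}^m\langle h_a\rangle_{Q_j}.
\]
So the drift dominates $\IE_Q[h(\osc_j\psi)^2]$.

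\smallskip\noindent\textbf{Step 3: Telescoping.}
The sum of all drifts of $\Psi$, multiplied by $|Q|$, is at most the sum of $|Q|\IE_Q\Psi$ over the smallest boxes in $R$. By H\"older's inequality, this is $\lesssim\int_RF^r$ for some $r$. Steps 1 and 2 now give the claim with $\psi$ in place of $g$. The same holds for $\psi'=2+\sum_ah_a$, which corresponds to $g=1$. As $g=\psi-\psi'+1$, we are done.
\end{proof}

The weight in the last lemma is what allows us to reach the exponent $2$.

\begin{lem}\label{lem:embed}
Let $X\in\cA_S$ and $j\notin S$. If $\phi_k\in\ran E_k^j$ and $F_0=\sup_k|\phi_k|$, then
\[
\sum_k\|\sd_k^jX_k\phi_k\|^2\lesssim\|F_0\|^2 .
\]
\end{lem}

\begin{proof}
We may assume that $X=X_U\in\cA_U$ is scalar. After freezing the other variables, $U\cup\{j\}$ contains all directions. On $Q\in\cD_k$ with $j(k)=j$ we have
\[
|\sd_k^jX_k\phi_k(x)|\leq\fint_Q\osc_j\sk_U(x_U,y_U)\,F_0(y)\d y .
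\]
Let $r$ be the exponent from Lemma~\ref{lem:carleson} for $g=\sk_U$ and $h=F(y)$, and put $p=2-1/r$. By the Cauchy--Schwarz inequality,
\[
\int_Q|\sd_k^jX_k\phi_k|^2\leq|Q|\,\IE_Q\big[F_0(y)^{1/r}(\osc_j\sk_U)^2\big]\fint_QF_0^p .
\]
Let $\mathfrak M$ be the maximum of $F_0$ and of $(\fint_QF_0^p)^{1/p}$ over all boxes containing the given point. As $p<2$, we have $\|\mathfrak M\|\lesssim\|F_0\|$.

For $\lambda\in2^\IZ$, consider the boxes with $\lambda^p<\fint_QF_0^p\leq(2\lambda)^p$. The maximal ones, $R$, are disjoint and lie in $\{\mathfrak M>\lambda\}$. Apply Lemma~\ref{lem:carleson} to truncations of $F=(1+F_0/\lambda)^{1/r}$. These boxes then contribute at most a constant times
\[
\lambda^{p+1/r}\sum_R\int_R(1+F_0/\lambda)\leq2\lambda\int_{\{\mathfrak M>\lambda\}}\mathfrak M .
\]
The sum over $\lambda$ is $\lesssim\|\mathfrak M\|^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:filt}}
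We show by induction on $|S|$ that every $X\in\cA_S$ has square summable increments and satisfies
\begin{equation}\label{typeII}
\sum_k\|\sd_k^jX_kf\|^2\lesssim\|f\|^2\qquad(j\notin S).
\end{equation}
Both claims are clear for $S=\emptyset$.

Fix $i\in S$ and, in the notation of \eqref{wood}, put $w_k=H_kE_k^iX_k^2f$. At a step with $j(k)=i$, the operators $X^0,X^1,X^2,W$ do not change. For $\dot w_k=w_{k+1}-w_k$ we find
\begin{equation}\label{incr}
E_k^iW_k\dot w_k=0,\qquad\dot w_k=H_{k+1}\sd_k^i(X_k^2f-W_kw_k).
\end{equation}
We use \eqref{typeII} for $X^2$, Lemma~\ref{lem:embed} for $W$, and the maximal estimate for $w$. This gives
\begin{equation}\label{wsum}
\sum_{j(k)=i}\|\dot w_k\|^2\lesssim\|f\|^2 .
\end{equation}
Since $(X_{k+1}-X_k)f=X_k^1\dot w_k$, the increments of $X$ are square summable.

For \eqref{typeII}, we may assume $X=X_S$ by Lemma~\ref{lem:structure}\,(i) and induction. Then $X^0=0$ for every $i\in S$. Put $v_k=\|E_k^jX_kf\|^2\lesssim\|f\|^2$. At steps in direction $j$, this increases by $\|\sd_k^jX_kf\|^2$. At the other steps outside $S$ it does not change. So it suffices to bound the sum of $|v_{k+1}-v_k|$ over the steps with $j(k)=i\in S$.

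Let $V=(X^1)^*E^jX^1\in\cA_{(S\cup\{j\})\setminus\{i\}}$. At such a step,
\[
v_{k+1}-v_k=2\Re\langle V_kw_k,\dot w_k\rangle+\langle V_k\dot w_k,\dot w_k\rangle .
\]
For $w_k'=H_k^*E_k^iV_kw_k$ we have $E_k^i(V_kw_k-W_k^*w_k')=0$. Together with \eqref{incr}, this yields
\[
\langle V_kw_k,\dot w_k\rangle=\langle\sd_k^i(V_kw_k-W_k^*w_k'),\dot w_k\rangle .
\]
The maximal estimate applies to $w$ and $w'$, so Lemma~\ref{lem:embed} and \eqref{wsum} complete the proof.\qed

\section{Principal part approximation}\label{sec:ppa}

We now add a variable in which the symbol has constant rank. Points are written as $(x,y)\in\R^d\times\prod_{j=1}^N\R^{d_j}$. The operators $E_k$ and $S_k$ from \eqref{SE} act in $x$, and $E_k^j$ averages in $y_j$ over dyadic cubes of sidelength $2^{-k}$. Fix subspaces $K_*\subset K_j\subset\C^M$, let $\pi_U$ be the orthogonal projection onto $K_*+\sum_{j\in U}K_j$, and put
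\begin{equation}\label{Pprime}
P_k'\coloneqq\sum_{U\subset\{1,\dots,N\}}\pi_U\prod_{j\in U}E_k^j\prod_{j\notin U}(1-E_k^j).
\end{equation}
Let $T_*$ be a constant rank symbol on $\R^d$ that acts on $K_*$, and let $\Gamma$ be the Fourier multiplier in $x$ that projects onto $\ker T_*(\xi)$.

\begin{prop}\label{prop:model}
The nest $P_k\coloneqq\Gamma(1-S_k)+S_kP_k'$ is good. For $d=0$ we read this as $P_k=P_k'$.
\end{prop}

We use resolvents at a small multiple $\eps$ of the scale as test functions, as in \cite{AHLMcT}. Off-diagonal estimates are needed only for derivatives in one group of variables, as in the parabolic argument of \cite{AEN}.

\begin{proof}
By dilation, it suffices to bound $\sum_{0\leq k<m}\|\Delta_kf\|^2$ uniformly in $m$. We use the schedule that refines all directions in turn. Formula \eqref{Pprime} defines an orthogonal projection at the intermediate times, too. If $d=0$, then $(P'CP'+1-P')^{-1}P'\in\cA$, and Theorem~\ref{thm:filt} applies. From now on, $d\geq1$.

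\smallskip\noindent\textbf{Step 1: Resolvents in $x$.}
In Steps 1 and 2, $y$ is a parameter. The symbol
\[
T_\circ(\xi)v\coloneqq\big(T_*(\xi)\pi_\emptyset v,\ \xi\otimes(1-\pi_\emptyset)v\big)
\]
has constant rank and kernel $\ker T_*(\xi)$. Let $t_k=\eps2^{-k}$, where $\eps\leq1$ is a power of $2$ to be fixed in Step 2, and put
\[
R_k\coloneqq(C+t_k^2T_\circ^*T_\circ)^{-1},\qquad\Theta_k\coloneqq t_kT_\circ R_k,\qquad\tilde\Theta_k\coloneqq t_kT_\circ R_k^* .
\]
Apply Theorem~\ref{thm:AKM} to $\bigl(\begin{smallmatrix}0&T_\circ\\T_\circ^*&0\end{smallmatrix}\bigr)$ and $B=1\oplus C^{-1}$. By the resolvent identity, we may discretize the integral and obtain $\sum_k\|\Theta_kg\|^2\lesssim\|g\|^2$. The same holds for $\tilde\Theta_k$.

If $t_k|\nabla\phi|$ is small, then conjugation by $e^\phi$ changes $t_kT_\circ$ by a small bounded operator. This gives the usual off-diagonal estimates
\[
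\|1_JB_k1_{J'}\|\lesssim e^{-c\dist(J,J')/t_k}\qquad(B_k=R_k,\Theta_k,\tilde\Theta_k).
\]
So these operators act on bounded functions. The matrices $B_k1$ have bounded $\L^2$-averages on cubes of sidelength $t_k$. Put $\gamma_k=\Theta_k1$ and $\tilde\gamma_k=\tilde\Theta_k1$. Splitting $1=1_{3I}+1_{(3I)^c}$, we get, uniformly in $\eps$,
\begin{equation}\label{carl}
\sum_{l\geq k}\int_I|\gamma_l|^2+|\tilde\gamma_l|^2\lesssim|I|\qquad(I\text{ dyadic of sidelength }2^{-k}).
\end{equation}
Let $\lambda\in\ran E_l$ with $l\leq k$. On a dyadic cube $J$ of sidelength $t_k$ we have $B_k\lambda-(B_k1)\lambda=B_k(\lambda-\lambda|_J)$. The off-diagonal estimates and \eqref{transl} therefore yield
\begin{equation}\label{ppa}
\|B_k\lambda-(B_k1)\lambda\|\lesssim2^{(l-k)/2}\|\lambda\| .
\end{equation}
In the same way, for $I$ as in \eqref{carl}, $l\geq k$, and $J$ dyadic of sidelength $t_l$,
\begin{equation}\label{layer}
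\|B_l1_I-(B_l1)1_I\|_{\L^2(J)}\lesssim|J|^{1/2}e^{-c\dist(J,\partial I)/t_l}.
\end{equation}

\smallskip\noindent\textbf{Step 2: Effective coefficients.}
For $0\leq k\leq m$, define
\[
\bar a_k\coloneqq E_k(R_k1),\qquad\alpha_l\coloneqq\tfrac32E_l(\tilde\gamma_{l+1}^*\gamma_l),\qquad a_k\coloneqq E_k\Big(R_m1-\sum_{l=k}^{m-1}\alpha_l\Big).
\]
By \eqref{carl}, $E_k\sum_{l\geq k}|\alpha_l|\lesssim1$. The resolvent identity reads $R_{l+1}-R_l=\frac32\tilde\Theta_{l+1}^*\Theta_l$, so that
\[
\int_I(R_{l+1}1-R_l1)=\tfrac32\int(\tilde\Theta_{l+1}1_I)^*\gamma_l .
\]
Replace $\tilde\Theta_{l+1}1_I$ by $\tilde\gamma_{l+1}1_I$ and estimate the error by \eqref{layer} and the Cauchy--Schwarz inequality. Summing over $l$, we obtain on $I$ that
\[
|a_k-\bar a_k|\lesssim\eps^{1/2}\sum_{l\geq k}2^{(k-l)/2}\Big(\frac1{|I|}\int e^{-c2^k\dist(x,I)}|\gamma_l|^2\d x\Big)^{1/2}.
\]
In view of \eqref{carl}, this implies
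\begin{equation}\label{aerr}
|a_k-\bar a_k|\lesssim\eps^{1/2},\qquad\sum_{k\leq l\leq m}\int_I|a_l-\bar a_l|^2\lesssim|I| .
\end{equation}

Next, let $v$ be a unit vector and $u=R_k(1_Iv)$. Then $\Re\langle u,1_Iv\rangle\gtrsim\|u\|^2+\|t_kT_\circ u\|^2$. Testing the equation for $u$ with $v$ times a bump function on $I$ shows that the right-hand side is $\gtrsim|I|$. By \eqref{layer},
\[
\langle\bar a_kv,v\rangle=|I|^{-1}\langle u,1_Iv\rangle+O(\eps^{1/2})\quad\text{on }I .
\]
We can therefore fix $\eps$ such that the $a_k$ are uniformly elliptic.

\smallskip\noindent\textbf{Step 3: The effective problem.}
Let $\lambda_k\in\ran E_k$ be the solution of
\begin{equation}\label{eff}
P_k'\lambda_k=P_k'E_kf,\qquad(1-P_k')a_k\lambda_k=0,
\end{equation}
which exists by ellipticity. With $\dot\lambda_0=\lambda_0$ and $\dot\lambda_k=\lambda_k-\lambda_{k-1}$, we claim that
\begin{equation}\label{lambda}
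\sum_{k=0}^m\|\dot\lambda_k\|^2+\big\|\sup_k|\lambda_k|\big\|^2\lesssim\|f\|^2 .
\end{equation}

To apply Theorem~\ref{thm:filt}, we express $a_k$ through bounded martingales. Add a variable $s\in\R$ and let $E_k^0$ be the dyadic average in $(x,s)$. Let $r_l(s)$ be $\pm1$ on the two halves of each dyadic interval of length $2^{-l}$. Each entry of $\alpha_l$ is a linear combination of four non-negative functions $\alpha_l^+$. For a large constant $c$, the functions
\[
z_k\coloneqq c-E_k\sum_{l=k}^{m-1}\alpha_l^+
\]
satisfy $1\leq z_k\leq E_kz_{k+1}$ and $z_m=c$. Put $\theta_l=\arccos(z_l/E_lz_{l+1})$ and $b=c\exp(\i\sum_{0\leq l<m}\theta_lr_l)$. Downward induction on $k$ gives
\[
E_k^0b=z_k\exp\Big(\i\sum_{0\leq l<k}\theta_lr_l\Big).
\]
If $b'$ is constructed from $c+1$ in place of $c$, then $2z_k+1=|E_k^0b'|^2-|E_k^0b|^2$. Since $(E_k^0b)E_k^0=E_k^0bE_k^0$ as operators, it follows that $\hat a\coloneqq aE^0+1-E^0$ belongs to $\cA$, with bounds independent of $m$.

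The operator $P'+(1-P')\hat a$ is block triangular with uniformly accretive diagonal blocks, at all times of the schedule. Hence
\[
X\coloneqq(P'+(1-P')\hat a)^{-1}P'E^0\in\cA .
\]
When all directions are at scale $2^{-k}$, it maps $f\otimes1_{[0,1)}$ to $\lambda_k\otimes1_{[0,1)}$. So \eqref{lambda} follows from Theorem~\ref{thm:filt}.

\smallskip\noindent\textbf{Step 4: Conclusion.}
Put $u_k=R_k\lambda_k$. Apply \eqref{ppa} to each term of $\lambda_k=\sum_{l\leq k}\dot\lambda_l$. Apply the dyadic Carleson embedding in $x$ to \eqref{carl} and \eqref{aerr}, using the maximal bound in \eqref{lambda}. The result is
\begin{equation}\label{final}
\sum_{k=0}^m\|t_kT_\circ u_k\|^2+\|E_ku_k-a_k\lambda_k\|^2\lesssim\|f\|^2 .
\end{equation}
We now estimate the two terms in \eqref{cea} for $u=u_k$. First,
\[
(1-P_k)u_k=(1-\Gamma)(1-S_k)u_k+S_k(1-P_k')(1-\pi_\emptyset)(u_k-E_ku_k)+S_k(1-P_k')(E_ku_k-a_k\lambda_k).
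\]
By constant rank and Poincar\'e's inequality, the first two terms are $\lesssim2^{-k}\|T_\circ u_k\|$. So all three are controlled by \eqref{final}.

For the second term we may assume $\Gamma f=0$, because $\Delta_kC\Gamma=0$ and $\Gamma C\Gamma$ is invertible on $\ran\Gamma$. We have $Cu_k=\lambda_k-t_k^2T_\circ^*T_\circ u_k$ and $\|T_\circ P_{k+1}\|\lesssim2^k$. By \eqref{final}, it remains to treat $P_{k+1}(f-\lambda_k)$. By \eqref{eff}, this equals
\[
-\Gamma(1-S_{k+1})\lambda_k+S_{k+1}P_{k+1}'(1-E_{k+1})f+S_{k+1}P_{k+1}'\dot\lambda_{k+1}.
\]
According to \eqref{SE}, its norm is at most a constant times
\[
\sum_{l\leq k+1}2^{(l-k)/2}\|\dot\lambda_l\|+\sum_{l>k}2^{k-l}\|(E_{l+1}-E_l)f\| .
\]
The sum of the squares over $k$ is $\lesssim\|f\|^2$ by \eqref{lambda}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

By Propositions~\ref{prop:red} and \ref{prop:nec}, it remains to show that (c) implies that $T$ is good. We assume (c) and compare the spectral nest with the model from Proposition~\ref{prop:model}.

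\begin{lem}\label{lem:decomp}
Let $\zeta\in Z$. There are finitely many $\zeta_j\in Z$ with $K_j\coloneqq K(\zeta_j)\subset K(\zeta)$ and the following property, where $W_j\coloneqq\{\xi:T(\xi)K_j=0\}$. For all $\xi\in\R^n$, every $v\in K(\zeta)$ can be written as $v=v_0+\sum_jv_j$ with
\[
v_0\in K(\xi),\qquad v_j\in K_j,\qquad\sum_j\dist(\xi,W_j)|v_j|\lesssim|T(\xi)v| .
\]
\end{lem}

\begin{proof}
We use induction on $\dim K(\zeta)$ and include $\zeta$ among the $\zeta_j$. Let $W=\{\xi:T(\xi)K(\zeta)=0\}$. The claim is trivial for $\xi\in W$, and it is invariant under dilations of $\xi$ and translations by $W\ni\zeta$. So it suffices to consider $\xi$ on a small sphere in $\zeta+W^\perp$ centered at $\zeta$. There, $K(\xi)\subset K(\zeta)$ by \eqref{dec}. By compactness, we may work near one point $\zeta'$ of this sphere.

If $\zeta'\notin Z$, write $v=v_0+w$ with $v_0\in K(\xi)$ and $w\perp K(\xi)$. Then $w\in K(\zeta)$ and $|w|\lesssim|T(\xi)v|$. If $\zeta'\in Z$, then $K(\zeta')\subsetneq K(\zeta)$, since $\zeta'\notin W$. By \eqref{dec} at $\zeta'$, we can write $v=v'+w$ with $v'\in K(\zeta')$, $w\in K(\zeta)$ and $|T(\xi)v'|+|w|\lesssim|T(\xi)v|$. The induction hypothesis applies to $v'$.
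\end{proof}

\subsection{Comparison with the model}
We fix $K_j$ and $W_j$ as in the lemma for $\zeta=0$, and we put
\[
K_*\coloneqq\bigcap_{\zeta\in Z}K(\zeta),\qquad W_*\coloneqq\{\xi:T(\xi)K_*=0\}.
\]
Then $Z\subset W_*$ and $W_j\subset W_*$. The set $Z$ is a proper algebraic subset of $\R^n$, and on its complement the projection onto $K(\xi)$ is a rational function. For each $\zeta\in Z$, the inclusion $K(\xi)\subset K(\zeta)$ holds near $\zeta$ by \eqref{dec}, and hence for all $\xi\notin Z$. Thus $K(\xi)\subset K_*$ for $\xi\notin Z$. It follows that $T_*\coloneqq T|_{K_*}$ depends only on the component $\xi'$ of $\xi$ in $W_*^\perp$, that it has constant rank on $W_*^\perp$, and that $\ker T_*(\xi')=K(\xi)$ for $\xi'\neq0$.

Proposition~\ref{prop:model} provides a good nest $P$ on $W_*^\perp\times\prod_jW_j^\perp$. We replace the averages $E_k^j$ by the Fourier projections $S_k^j$, one index $j$ at a time. Write $P_k=P_k^\flat+P_k^\sharp E_k^j$, where $P^\flat$ and $P^\flat+P^\sharp$ are nests that do not act on $y_j$, and let $\tilde P_k=P_k^\flat+P_k^\sharp S_k^j$. For $k\leq l$ we have
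\[
(1-\tilde P_l)P_k=P_l^\sharp P_k^\sharp(1-S_l^j)E_k^j,
\]
and similarly with the roles reversed. By \eqref{SE}, the two nests are comparable.

We arrive at a good translation invariant nest. We pull it back by the map that sends $\xi$ to its components in $W_*^\perp$ and in the $W_j^\perp$. By Lemma~\ref{lem:transf}\,(i), the nest $q_k(\xi)$ on $\R^n$ with ranges
\[
\ran q_k(\xi)=\begin{cases}K(\xi)&\text{if }|\xi'|>2^k,\\[2pt] K_*+\sum_{j:\,\dist(\xi,W_j)\leq2^k}K_j&\text{if }|\xi'|\leq2^k\end{cases}
\]
is good.

Let $p_k(\xi)$ be the spectral nest of $T$, let $\xi\notin Z$ and $k\leq l$. Only finitely many sums of subspaces occur above, so $|T(\xi)v|\lesssim2^k|v|$ on $\ran q_k(\xi)$. This gives $|(1-p_l)q_k|\lesssim2^{k-l}$. Conversely, decompose $v\in\ran p_k(\xi)$ as in Lemma~\ref{lem:decomp}. The vector $v_0$ and all $v_j$ with $\dist(\xi,W_j)\leq2^l$ lie in $\ran q_l(\xi)$. The other $v_j$ satisfy $|v_j|\lesssim2^{k-l}|v|$. Thus $|(1-q_l)p_k|\lesssim2^{k-l}$. By Lemma~\ref{lem:nests}\,(iv), $T$ is good, and Theorem~\ref{thm:main} is proved.\qed

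\subsection{Proof of Corollary~\ref{cor:main}}
In (i), $T(\xi)$ is the direct sum of the functionals on the complexified $V_j$ given by the projections of $\xi$, and $Z=\bigcup_jV_j^\perp$. At $\zeta\in Z$, the $j$-th block satisfies \eqref{cond} if $\zeta\in V_j^\perp$. Otherwise it is surjective at $\zeta$, and \eqref{cond} holds exactly when $\dim V_j=1$. So (c) says that every $V_j$ of dimension at least two is contained in all $V_i$. This is the stated alternative.

In (ii), commuting $A_j$ can be diagonalized simultaneously, which reduces matters to (i). Conversely, assume (c). Choose an open set of $\eta\in\R^{n-1}$ on which the eigenvalues $\lambda(\eta)$ of $\sum_{j\geq2}\eta_jA_j$ have constant multiplicities. By \eqref{dec} at the points $(-\lambda(\eta),\eta)\in Z$, the eigenspaces are locally constant. Hence one basis diagonalizes all $A_j$.\qed

\end{document}
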